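# A complete Bethe ansatz for the Gaudin model of a simple Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mukhin, Tarasov and Varchenko identified the algebra of functions on the critical set of the $\mathfrak{gl}_{N+1}$ master function with the Bethe algebra of a subspace of the multiplicity space. That subspace can be proper, and even zero. We prove a version that covers the whole multiplicity space, for every simple Lie algebra, all dominant integral weights and all distinct evaluation points. We use non-isolated critical points, at which the usual Bethe vector vanishes, and sum the weight function over subsets of the Bethe roots. This gives an explicit formula for every eigenvector and every generalized eigenvector.

## 1. Introduction

### 1.1. Setting

Let $\mathfrak g$ be a complex simple Lie algebra of rank $r$. Identify its Cartan subalgebra $\mathfrak h$ with $\mathfrak h^*$ by an invariant form $(\,,)$. Let $\alpha_i,\alpha_i^\vee$ be the simple roots and coroots, and choose simple root vectors with $[e_i,f_i]=\alpha_i$. Write $w\cdot\lambda=w(\lambda+\rho)-\rho$, and let $w_0$ be the longest element of the Weyl group.

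Fix dominant integral weights $\lambda_1,\dots,\lambda_n$ and distinct points $z_1,\dots,z_n\in\mathbb C$. Let $V=\bigotimes_sV_{\lambda_s}$ be the tensor product of the irreducible modules. It has highest vector $v=\bigotimes_s v_s$ of weight $\Lambda=\sum_s\lambda_s$, and tensor Shapovalov form $\mathsf S$.

Let $M_\nu\subset V$ be the space of singular vectors of weight $\nu$. Let $\mathcal B_\nu\subset\operatorname{End}M_\nu$ be its Bethe algebra, whose definition is recalled in §2. For a character $\sigma$ of $\mathcal B_\nu$, let $\mathcal B_\sigma$ be the corresponding local factor and $M_\sigma$ the full generalized eigenspace.

Let $\beta=\sum_i l_i\alpha_i=\beta_1+\dots+\beta_l$, where $\beta_j=\alpha_{i(j)}$. We call $i(j)$ the colour of $j$. The master function is
$$\Phi(t)=\prod_{j<k}(t_j-t_k)^{(\beta_j,\beta_k)}\prod_{j,s}(t_j-z_s)^{-(\lambda_s,\beta_j)}.$$
Let $U\subset\mathbb C^l$ be the complement of the hyperplanes that occur with nonzero exponent. The critical scheme $C=C_\beta\subset U$ is defined by the Bethe equations
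$$\Psi_j:=-\frac{\partial\log\Phi}{\partial t_j}=\sum_s\frac{(\lambda_s,\beta_j)}{t_j-z_s}-\sum_{k\ne j}\frac{(\beta_k,\beta_j)}{t_j-t_k}=0.$$
The group $\Sigma$ of colour-preserving permutations acts freely on $U$ and preserves $C$.

For $J\subset[l]=\{1,\dots,l\}$, put $\beta_J=\sum_{j\in J}\beta_j$. The weight function of [SV] in the variables $(t_j)_{j\in J}$ is
$$\omega_J=\sum\ \bigotimes_{s=1}^n\frac{f_{i(j_1)}\cdots f_{i(j_m)}v_s}{(t_{j_1}-t_{j_2})\cdots(t_{j_{m-1}}-t_{j_m})(t_{j_m}-z_s)}.$$
The sum runs over all distributions of $J$ into $n$ ordered lists, and $(j_1,\dots,j_m)$ denotes the $s$-th list. An empty list contributes $v_s$. The vector $\omega_J$ has weight $\Lambda-\beta_J$. The usual Bethe vector at $p\in C$ is $\omega_{[l]}(p)$.

### 1.2. Best previous results

- **Local algebras.** For $\mathfrak{gl}_{N+1}$ and dominant $\nu=\Lambda-\beta$, Mukhin, Tarasov and Varchenko [MTV] identify the regular representation of $\mathcal O(C)$ with a $\mathcal B_\nu$-submodule of $M_\nu$. For any simple $\mathfrak g$, Varchenko [V] proves that Bethe vectors at isolated critical points are nonzero, and obtains isomorphisms of algebras under additional assumptions.
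- **The spectrum.** For any simple $\mathfrak g$, Rybnikov [R] proves that $M_\nu$ is cyclic and identifies the spectrum with monodromy-free opers. Lu [Lu] deduces that $\mathcal B_\nu$ is Frobenius. These results do not construct the eigenvectors from Bethe roots.
- **Critical sets.** Mukhin and Varchenko [MV1] and Frenkel [Fr1, Fr2] describe the sets of critical points by flag varieties of the Langlands dual group.
- **Completeness.** The usual Bethe vectors form a basis for generic $z$ in special cases, for example [ScV, LMV, LM]. This is false in general. Mukhin and Varchenko [MV2] found $\mathfrak{sl}_3$ examples with $M_\nu\neq0$ and $C_{\Lambda-\nu}=\varnothing$ for all $z$. Frenkel [Fr2, §5.5] proposes a construction of missing eigenvectors in some cases.

### 1.3. New results

Define
$$\Omega_\nu(t)=\sum_{J\subset[l],\ \beta_J=\Lambda-\nu}\omega_J(t).\tag{1}$$
If $\nu=\Lambda-\beta$, this is the usual weight function.

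**Theorem A (all critical points).** *Suppose $C=C_\beta$ is nonempty. Then $\Lambda-\beta=w\cdot\nu$ for a unique $w$ and a unique dominant integral $\nu$, and the following hold for every $p\in C$.*

1. *The vector $\Omega_\nu(p)$ is a nonzero eigenvector of $\mathcal B_\nu$ in $M_\nu$. It depends only on its character $\sigma$, and not otherwise on $p$ or $w$.*
2. *The scheme $C/\Sigma$ is isomorphic to an open subscheme of $\operatorname{Spec}\mathcal B_\nu\times\mathbb A^{\ell(w)}$. The first projection is given by a homomorphism $\kappa:\mathcal B_\nu\to\mathcal O(C)$ satisfying $b\,\Omega_\nu=\kappa(b)\Omega_\nu$.*
3. *Let $L\ni p$ be an affine subspace of codimension $\ell(w)$ transversal to $C_{\rm red}$, and put $A_p=\mathcal O_{C\cap L,p}$. Then $\kappa$ induces an isomorphism $\mathcal B_\sigma\cong A_p$. The map $m\mapsto\mathsf S(m,\Omega_\nu)$ identifies $M_\sigma$ with the regular representation of $A_p$.*
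4. *If $w=1$ or $w=w_0$, then $A_p$ is the Milnor algebra of $\log\Phi|_L$ at $p$. With $(\,,)_p$ its Grothendieck residue form, the map*
$$\alpha_p:A_p\to M_\sigma,\qquad\varphi\mapsto(\varphi,\Omega_\nu)_p,$$
*is an isomorphism of $\mathcal B_\sigma$-modules.*

**Theorem B (completeness).** *Suppose $M_\nu\ne0$, and take $\beta=\Lambda-w_0\cdot\nu$.*

1. *Every eigenvector of $\mathcal B_\nu$ is a multiple of $\Omega_\nu(p)$ for some $p\in C_\beta$. The coordinates of $p$ can be chosen distinct from each other and from the $z_s$.*
2. *Choose one point $p$ above each connected component of $C_\beta/\Sigma$. Then $\kappa:\mathcal B_\nu\to\prod_pA_p$ and $\bigoplus_p\alpha_p:\bigoplus_pA_p\to M_\nu$ are isomorphisms.*
3. *The map $m\mapsto\mathsf S(m,\Omega_\nu)$ embeds $M_\nu$ in $\mathcal O(C_\beta)$. Its image is the subalgebra $\kappa(\mathcal B_\nu)\cong\mathcal B_\nu$.*

The main results of [MTV] are contained in the case $\mathfrak g=\mathfrak{sl}_{N+1}$, $w=1$ of Theorem A. Theorem B shows in particular that every Bethe algebra $\mathcal B_\nu$ is a product of Milnor algebras. When $\mathcal B_\nu$ is semisimple, as it is for generic $z$ and all real $z$ [R, Cor. 3.4], the vectors $\Omega_\nu(p)$ in Theorem B(2) form a basis of $M_\nu$.

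**Example.** Take $\mathfrak g=\mathfrak{sl}_3$, two adjoint modules, $z=(1,-1)$ and $\nu=0$. This is a counterexample from [MV2]: the usual equations, with $\beta=2\alpha_1+2\alpha_2$, have no solution. Theorem B uses $\beta=4\alpha_1+4\alpha_2$. The roots of $u^4+1$ (colour 1) and $u^4+4u^2+1$ (colour 2) solve these equations. The sum (1) has 36 terms and is a nonzero invariant vector.

**Method and credit.** We show that $\sum_J\omega_J$, summed over all subsets, is an eigenvector for the model twisted by a principal nilpotent element. It is nonzero because its top component is $v$. We then show that its lowest component is (1). Passing from the nilpotent twist to the untwisted model through the principal grading is an idea of [R]. Section 5 is a scheme-theoretic refinement of the flag variety picture of [MV1, Fr1]. For the rank one XXX chain, related sums over subsets appear in [BP], and eigenvectors built from dual Bethe roots appear in [GLS].

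## 2. Results used

Let $\check G$ be the simply connected group of the Langlands dual Lie algebra $\check{\mathfrak g}$, whose Cartan subalgebra is $\mathfrak h^*$. Let $\check B=\check H\check N$ and $\check B_-=\check H\check N_-$ be opposite Borel subgroups. The Chevalley generators satisfy $[E_i,F_i]=\alpha_i$ and $[\lambda,E_i]=\langle\lambda,\alpha_i^\vee\rangle E_i$.

Put $F=\sum_iF_i$. Let $F+\operatorname{span}(P_1,\dots,P_r)$ be the Kostant slice, with $[\rho,P_k]=(D_k-1)P_k$.

**(K1)** [DS] Let $(R,\partial)$ be a commutative differential $\mathbb C$-algebra. The group $\check N(R)$ acts freely by conjugation on the operators $\partial+F+\check{\mathfrak b}\otimes R$. Each orbit contains exactly one operator of the form $\partial+F+\sum_kQ_kP_k$, with $Q_k\in R$.

Consequently, if two such operators over $R$ are conjugate by $x\in\check N(R')$ for a differential extension $R'\supset R$, then $x\in\check N(R)$.

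Write $Q_k[a]$ for the coefficients attached to $\partial+F-a$, where $a$ is $\mathfrak h^*$-valued. This is a differential polynomial of weight $D_k$, where the $m$-th derivative of $a$ has weight $m+1$.

Let $S_k\in U(\zeta^{-1}\mathfrak g[\zeta^{-1}])$ be the generators of the Feigin–Frenkel centre corresponding to the $Q_k$. They are $\mathfrak g$-invariant and homogeneous of degree $D_k$ in $\zeta^{-1}$. Their symbols are generators of $S(\mathfrak g\zeta^{-1})^{\mathfrak g}$. For $\chi\in\mathfrak g$, let $S_k(u;\chi)$ be the image of $S_k$ under
$$X\zeta^{-m}\mapsto\sum_s\frac{X^{(s)}}{(u-z_s)^m}+\delta_{m,1}(\chi,X).\tag{2}$$
The coefficients of the $S_k(u;\chi)$ at $u=\infty$ generate a commutative algebra $\mathcal A_\chi$; see [R, §2]. By definition, $\mathcal B_\nu$ is the image of $\mathcal A_0$ in $\operatorname{End}M_\nu$. Since $S_k$ is invariant, the map $\chi\mapsto S_k(u;\chi)$ is equivariant under the adjoint group of $\mathfrak g$. Put
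$$e=\sum_ie_i,\qquad f=\sum_if_i,\qquad a(u)=\sum_s\frac{\lambda_s}{u-z_s}-\sum_j\frac{\beta_j}{u-t_j}.$$

**(K2)** ([FFR]; [FFT, Thms 6.5, 6.7]; see also [MM, Thm 2.1].) Let $\mu\in\mathfrak h$. Suppose that the $t_j,z_s$ are pairwise distinct and $\Psi_j+(\mu,\beta_j)=0$ for all $j$. Then
$$S_k(u;\mu)\,\omega_{[l]}=Q_k[a+\mu]\,\omega_{[l]}.$$
This holds in tensor products of Verma modules with arbitrary highest weights, and hence in tensor products of their quotients.

**(K3)** The module $V$ is cyclic over $\mathcal A_f$ [FFRy, Cor. 5]. The module $M_\nu$ is cyclic over $\mathcal B_\nu$ [R, Thm 3.2], so $\dim M_\sigma=\dim\mathcal B_\sigma$.

**(K4)** [Lu, Prop. 2.4] The Cartan anti-involution $e_i\leftrightarrow f_i$ fixes each $S_k$. Thus $S_k(u;0)$ is self-adjoint for $\mathsf S$, and $S_k(u;e)$ is adjoint to $S_k(u;f)$. The form $\mathsf S$ is nondegenerate on $V$ and on $M_\nu$, hence on each $M_\sigma$.

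**(K5)** The no-monodromy relations hold in $\mathcal B_\nu$ ([R, Thm 3.2]; see [FFRy, §2.3]). Explicitly, consider
$$\nabla=\partial_u+F+\sum_kS_k(u;0)P_k$$
with coefficients in $\mathcal B_\nu\otimes\mathbb C(u)$. For each $s$, the operator $(u-z_s)^{-\lambda_s}\nabla(u-z_s)^{\lambda_s}$ is conjugate under $\check N(\mathcal B_\nu((u-z_s)))$ to one with coefficients in $\mathcal B_\nu[[u-z_s]]$.

By (K3) and (K4), $V^*$ is cyclic over $\mathcal A_e$. A joint eigenvector in $V$ killed by a cyclic covector is zero. Therefore
$$\text{every joint eigenspace of }\mathcal A_e\text{ in }V\text{ has dimension at most one.}\tag{3}$$

## 3. The sum over all subsets

Put $\Omega=\sum_{J\subset[l]}\omega_J$, so that $\Omega_\nu$ is its component of weight $\nu$.

Each $\omega_J$ is regular on $U$. Indeed, if $(\lambda_s,\beta_j)=0$, the terms with a pole at $t_j=z_s$ contain $f_{i(j)}v_s=0$. If $(\beta_j,\beta_k)=0$, the residues at $t_j=t_k$ cancel in pairs, because $f_{i(j)}$ and $f_{i(k)}$ commute.

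**Lemma 1.** *In any tensor product of highest weight modules,*
$$e\,\Omega=\sum_{J\subset[l]}\Big(\sum_{j\notin J}\Psi_j\Big)\omega_J.$$

*Proof.* We first check the following identity, which goes back to [SV]:
$$e\,\omega_J=\sum_{j\in J}\Big(\sum_s\frac{(\lambda_s,\beta_j)}{t_j-z_s}-\sum_{k\in J\setminus j}\frac{(\beta_k,\beta_j)}{t_j-t_k}\Big)\omega_{J\setminus j}.\tag{4}$$
The operator $e$ acts by deleting one letter $j$ from one list. Fix a term of $\omega_{J\setminus j}$ whose $s$-th list is $(k_1,\dots,k_m)$. Put $x_b=t_{k_b}$ for $b\le m$, and $x_{m+1}=z_s$.

Inserting $j$ in position $b$ multiplies the rational coefficient by
$$\frac1{t_j-x_b}-\frac1{t_j-x_{b-1}},$$
where the second term is omitted for $b=1$. Deleting $j$ by $e$ then gives the factor $(\beta_j,\lambda_s-\beta_{k_b}-\dots-\beta_{k_m})$. The sum over $b=1,\dots,m+1$ telescopes to
$$\frac{(\lambda_s,\beta_j)}{t_j-z_s}-\sum_{b=1}^m\frac{(\beta_{k_b},\beta_j)}{t_j-t_{k_b}}.$$
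Summing over $s$ proves (4).

Now sum (4) over all subsets. The coefficient of $\omega_J$ differs from $\sum_{j\notin J}\Psi_j$ by the sum of $(\beta_j,\beta_k)/(t_j-t_k)$ over ordered pairs of distinct $j,k\notin J$. That sum vanishes by antisymmetry. ∎

**Proposition 2.** *In $(V\otimes\mathcal O(C))[[u^{-1}]]$ we have*
$$S_k(u;e)\,\Omega=Q_k[a]\,\Omega.\tag{5}$$

*Proof.* Since $C$ may be nonreduced, we embed it in a smooth family. Add $l$ new points $z_{n+1},\dots,z_{n+l}$, carrying Verma modules with variable highest weights. Let $\mu\in\mathfrak h$ also vary. In this proof, $\Psi_j,\Omega,\Lambda,a$ refer to the enlarged data.

Let $U'\subset U$ be the set where no $t_j$ equals a new point. Let $\widetilde C\subset U'\times\mathfrak h^{l+1}$ be defined by $\Psi_j+(\mu,\beta_j)=0$. For fixed $(t,\mu)$, this is an inhomogeneous linear system for the new weights. It has rank $l$, because it splits by colours into Cauchy systems, and variables of the same colour are distinct. Hence $\widetilde C$ is an affine bundle over $U'\times\mathfrak h$, so it is reduced and irreducible.

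Consider the dense open subset of $\widetilde C$ where all $t_j,z_s$ are distinct, $\mu$ is regular, and $(\mu,\beta_J)\ne0$ for all nonempty $J$. At such a point, Lemma 1 gives $e\Omega=-\sum_J(\mu,\beta-\beta_J)\omega_J$. Therefore
$$(\mu+e)\Omega=(\mu,\Lambda-\beta)\Omega.$$
Choose $\mathsf n\in\exp\mathfrak n_+$ with $\operatorname{Ad}(\mathsf n)\mu=\mu+e$. The vector $\mathsf n\,\omega_{[l]}$ satisfies the same equation, and has the same component of weight $\Lambda-\beta$ as $\Omega$.

Their difference lies in the sum of the weight spaces of weights $\Lambda-\beta+\beta_J$ with $J\neq\varnothing$. On that sum, $\mu+e-(\mu,\Lambda-\beta)$ is triangular and invertible. Thus $\Omega=\mathsf n\,\omega_{[l]}$. By (K2) and equivariance,
$$S_k(u;\mu+e)\,\Omega=Q_k[a+\mu]\,\Omega.$$

Identify the Verma modules with $U(\mathfrak n_-)$. Then the coefficients of both sides are regular functions on the reduced scheme $\widetilde C$, so the identity holds over $\mathcal O(\widetilde C)$. Set $\mu$ and the new weights equal to zero, and project the new modules onto their trivial quotients. This gives (5) on the scheme $C\cap U'$. As the new points vary, the sets $U'$ cover $U$. ∎

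## 4. The lowest component

**Proposition 3.** *Suppose $C\neq\varnothing$. Then $\Lambda-\beta=w\cdot\nu$ for a unique $w$ and a unique dominant integral $\nu$. The element $\Omega_\nu$ lies in $M_\nu\otimes\mathcal O(C)$ and vanishes at no point of $C$. There is a homomorphism $\kappa:\mathcal B_\nu\to\mathcal O(C)$ with*
$$\kappa(S_k(u;0))=Q_k[a],\qquad b\,\Omega_\nu=\kappa(b)\Omega_\nu\quad(b\in\mathcal B_\nu).$$
*Moreover, $\Omega\in V\otimes\kappa(\mathcal B_\nu)$.*

*Proof.* Grade $V$ by height, so that each $e_i$ has degree $1$. Write $S_k(u;\varepsilon e)=\sum_{m\geq0}\varepsilon^mS_{k,m}(u)$. By equivariance under the Cartan torus, $S_{k,m}(u)$ has degree $m$.

By (2) and the homogeneity of $S_k$,
$$S_{k,m}(u)=s_{k,m}u^{m-D_k}+O(u^{m-D_k-1}),$$
where $s_{k,m}\in U(\mathfrak g)$ acts diagonally. Hence the coefficient of $u^{m-D_k}$ in $S_k(u;e)$ is $s_{k,m}$ plus operators of degree greater than $m$.

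The elements $s_{k,m}$ generate $\mathcal A_e$ for the one-point model $n=1$, $z_1=0$. The $s_{k,0}$ generate the centre of $U(\mathfrak g)$. Let $\pi_k(\lambda)$ be the value of $s_{k,0}$ on a module of highest weight $\lambda$. By (K2) with $l=0$, we have $Q_k[\lambda/u]=\pi_k(\lambda)u^{-D_k}$. Hence
$$Q_k[a]=\pi_k(\Lambda-\beta)u^{-D_k}+O(u^{-D_k-1}).$$

On a finite-dimensional irreducible module, the common kernel of the $s_{k,m}$ with $m\ge1$ is a joint eigenspace of the one-point algebra. It contains the highest weight line, so it equals that line by (3). Thus their common kernel on $V$ is exactly the space of singular vectors.

Let $R$ be either $\mathcal O(C)$ or the residue field of a point of $C$. The image of $\Omega$ in $V\otimes R$ is nonzero, since its top component is $v\otimes1$. Let $\Omega_{\rm low}$ be its nonzero homogeneous component of least degree. Comparing the lowest degree terms in (5) gives
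$$S_k(u;0)\Omega_{\rm low}=Q_k[a]\Omega_{\rm low}.\tag{6}$$
Doing the same in the coefficient of $u^{m-D_k}$ gives
$$s_{k,m}\Omega_{\rm low}=0\quad(m\ge1),\qquad s_{k,0}\Omega_{\rm low}=\pi_k(\Lambda-\beta)\Omega_{\rm low}.$$

So $\Omega_{\rm low}$ is singular and has the central character of $\Lambda-\beta$. By Harish-Chandra's theorem, $\Lambda-\beta=w\cdot\nu$ with $\nu$ dominant integral, and $\Omega_{\rm low}\in M_\nu\otimes R$. Both $\nu$ and $w$ are unique because $\nu+\rho$ is regular dominant. It follows that $\Omega_{\rm low}=\Omega_\nu$ for each choice of $R$. Thus $\Omega_\nu$ is singular and nowhere zero.

In particular, the coordinates of $\Omega_\nu$ generate the unit ideal of $\mathcal O(C)$. By (6), each $b\in\mathcal B_\nu$ multiplies $\Omega_\nu$ by a function, and that function is therefore unique. This defines $\kappa$.

Finally, let $\xi_0\in V^*$ be cyclic over $\mathcal A_e$. By (5), $\xi(\Omega)\in\kappa(\mathcal B_\nu)\,\xi_0(\Omega)$ for every $\xi\in V^*$. Taking $\xi$ to be the coefficient of $v$ gives $1=\varphi\,\xi_0(\Omega)$ with $\varphi\in\kappa(\mathcal B_\nu)$. Then $\varphi$ is a non-zero-divisor in the finite-dimensional algebra $\kappa(\mathcal B_\nu)$, so it is invertible there. Hence $\xi_0(\Omega)$, and therefore every $\xi(\Omega)$, lies in $\kappa(\mathcal B_\nu)$. ∎

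## 5. The critical scheme

Fix $\nu$ with $M_\nu\ne0$ and a Weyl group element $w$. Put
$$\mathcal B=\mathcal B_\nu,\qquad\eta=w(\nu+\rho),\qquad\beta=\Lambda+\rho-\eta,\qquad\theta=u\partial_u.$$
Let $\check B_\eta\supset\check H$ be the Borel subgroup whose roots are negative on $\eta$. The group $\check N_w=\check N\cap\check B_\eta$ is an affine space of dimension $\ell(w)$, and $\check B_\eta=(\check B_\eta\cap\check B_-)\check N_w$.

Let $\Delta_i$ be the highest matrix coefficient of the $i$-th fundamental representation of $\check G$. It is left $\check N_-$-invariant and right $\check N$-invariant, and $\Delta_i(y^{\alpha_k})=y^{\delta_{ik}}$. The zero schemes of the $\Delta_i$ are distinct reduced irreducible divisors. Their complement is $\check N_-\check H\check N$.

Put
$$\tau=\prod_s(u-z_s)^{\lambda_s},\qquad T_i=\prod_s(u-z_s)^{\langle\lambda_s,\alpha_i^\vee\rangle}.$$
Conjugation by $\tau$, or by $u^\lambda$ for an integral weight $\lambda$, is defined over $\mathbb C(u)$. At infinity, we regard these as elements of $\check H(\mathbb C((u^{-1/d})))$ for a suitable fixed $d$. With $y_i=\prod_{i(j)=i}(u-t_j)$, we have
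$$\tau^{-1}(\partial_u+F-a)\tau=\partial_u+\Gamma_y,\qquad \Gamma_y=\sum_iT_iF_i+\sum_i\frac{y_i'}{y_i}\alpha_i.\tag{7}$$

The next lemma is a form of the classical normal form at a regular singular point.

**Lemma 4.** *Let $\mathsf G$ be $\check G$ or $\check B_-$, and let $A$ be a finite-dimensional commutative algebra. Suppose $q\in\mathsf G(A((u^{-1/d})))$ satisfies*
$$q^{-1}\theta(q)\in F-\eta+u^{-1}\operatorname{Lie}(\mathsf G)\otimes A[[u^{-1}]].$$
*Then $q=c\,u^{-\eta}h$, with $c\in\mathsf G(A)$, $h\in\mathsf G(A[[u^{-1}]])$ and $h(\infty)\in\check N_-(\mathbb C)$.*

*Proof.* Since $\eta$ is regular, right multiplication by an element of $\check N_-(\mathbb C)$ makes the constant term equal to $-\eta$. Right multiplication by $\exp(u^{-m}Y)$ then changes the coefficient of $u^{-m}$ by $-(m+\operatorname{ad}\eta)Y$, and leaves earlier coefficients unchanged. Inductively, we obtain $q=q_1h$ with
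$$q_1^{-1}\theta(q_1)=-\eta+\sum_{m\ge1}N_mu^{-m},\qquad[\eta,N_m]=-mN_m.$$
Then $q_2=q_1u^\eta$ satisfies $\theta(q_2)=q_2N$, where $N=\sum_mN_m$ is constant and nilpotent. In a faithful representation, the coefficient of $u^\gamma$ in $q_2$ is annihilated by $\gamma-N$. It therefore vanishes for $\gamma\neq0$, and $q_2$ is constant. ∎

**Lemma 5.** *There is $g\in\check G(\mathcal B[u])$ with the following properties.*

*(a) The operator $\partial_u+g^{-1}g'$ is conjugate to $\tau^{-1}\nabla\tau$ under $\check N(\mathcal B\otimes\mathbb C(u))$.*

*(b) For some $x_\infty\in\check N(\mathcal B\otimes\mathbb C(u))$, the element $q=gx_\infty\tau^{-1}u^{-\rho}$ satisfies*
$$q^{-1}\theta(q)\in F-\eta+u^{-1}\check{\mathfrak b}\otimes\mathcal B[[u^{-1}]],\qquad q=u^{-\eta}h,$$
*with $h$ as in Lemma 4.*

*(c) For every $\mathcal B$-algebra $A$ and every $c\in\check N_w(A)$, the polynomial $\Delta_i(cg)\in A[u]$ is monic of degree $l_i$.*

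*Proof.* By (K5), some $x_s\in\check N(\mathcal B((u-z_s)))$ conjugates $\tau^{-1}\nabla\tau$ to an operator regular at $z_s$. There is a rational $x$, with no finite poles outside the $z_s$, such that $x\in x_s\check N(\mathcal B[[u-z_s]])$ for every $s$. For the additive group this is the partial fraction decomposition. For $\check N$ it follows by induction along the lower central series. Hence
$$x^{-1}\tau^{-1}\nabla\tau x=\partial_u+\Gamma,\qquad\Gamma\in\check{\mathfrak g}\otimes\mathcal B[u].$$
Let $g:\mathbb C\to\check G(\mathcal B)$ be an entire solution of $g'=g\Gamma$.

At infinity,
$$u^\rho(u\nabla)u^{-\rho}=\theta+F-\rho+\sum_k\big(\pi_k(\nu)+O(u^{-1})\big)P_k.\tag{8}$$
So infinity is a regular singular point. Thus $g$ has polynomial growth in a faithful representation, and is a polynomial. This proves (a).

We have $Q_k[(w\cdot\nu)/u]=\pi_k(\nu)u^{-D_k}$. Therefore the operator (8), with its $O(u^{-1})$ terms omitted, is conjugate to $\theta+F-\eta$ under $\check N(\mathbb C(u))$. By (K1) for the derivation $\theta$, the conjugating element is constant. This gives $x_\infty$ and the first formula in (b). Lemma 4 gives the second, after multiplying $g$ on the left by a constant.

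For (c), write
$$cg=u^{-\eta}\,(u^\eta cu^{-\eta})\,h\,u^\rho\tau x_\infty^{-1}.$$
Here $u^\eta cu^{-\eta}=1+O(u^{-1})$, $h(\infty)\in\check N_-$, and $u^{\rho-\eta}\tau=u^\beta(1+O(u^{-1}))$. Hence $\Delta_i(cg)=u^{l_i}(1+O(u^{-1}))$. ∎

Identify $\mathbb C^l/\Sigma$ with the space of tuples $(y_i)$ of monic polynomials of degrees $l_i$. Lemma 5(c) defines a morphism
$$X:=\operatorname{Spec}\mathcal B\times\check N_w\longrightarrow\mathbb C^l/\Sigma,\qquad y_i=\Delta_i(cg).$$
Let $X^\circ$ be the preimage of the open set $U/\Sigma$.

**Proposition 6.** *This morphism induces an isomorphism $X^\circ\cong C/\Sigma$, under which the projection to $\operatorname{Spec}\mathcal B$ is given by $\kappa$.*

*Proof.* Let $\widetilde X=X\times_{\mathbb C^l/\Sigma}U$. We show that the projection to $U$ gives a bijection $\widetilde X(A)\to C(A)$ for every finite-dimensional local algebra $A$. Put $K=A\otimes\mathbb C(u)$.

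*The image lies in $C(A)$.* A point of $\widetilde X(A)$ consists of a homomorphism $\mathcal B\to A$, an element $c\in\check N_w(A)$, and a point $t\in U(A)$ with $y_i=\Delta_i(cg)$. The $y_i$ are units of $K$. Thus there is $x\in\check N(K)$ such that
$$b:=cgx=x_-\prod_iy_i^{\alpha_i},\qquad x_-\in\check N_-(K).$$
The element $b^{-1}b'$ lies in $\check{\mathfrak b}_-\otimes K$. By Lemma 5(a), it also lies in $\sum_iT_iF_i+\check{\mathfrak b}\otimes K$. Therefore
$$b^{-1}b'=\Gamma_y.\tag{9}$$
It follows that $x_-^{-1}x_-'=\sum_i\phi_iF_i$, where
$$\phi_i=T_i\prod_j(u-t_j)^{-\langle\beta_j,\alpha_i^\vee\rangle}.$$

Let $\epsilon_i:\check N_-\to\mathbb G_a$ be the homomorphism with $d\epsilon_i(F_k)=\delta_{ik}$. Then $\phi_i=\epsilon_i(x_-)'$, so $\phi_i$ has zero residues. For $i(j)=i$, put $\psi_j=(u-t_j)^2\phi_i$. The value $\psi_j(t_j)$ is a unit, and
$$\operatorname{Res}_{u=t_j}\phi_i=\psi_j'(t_j)=\frac{2\psi_j(t_j)}{(\alpha_i,\alpha_i)}\Psi_j(t).\tag{10}$$
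Thus $t\in C(A)$.

*Injectivity.* By (7), (9) and (K1), the homomorphism $\mathcal B\to A$ sends $S_k(u;0)$ to $Q_k[a]$. So it is $\kappa$ followed by evaluation at $t$. By (9) and freeness in (K1), $x$ is also determined by $t$. If $c_1$ and $c_2$ give the same $t$, then $c_1gx$ and $c_2gx$ both lie in $\check B_-(K)$. Hence $c_1c_2^{-1}\in\check B_-(K)\cap\check N(A)=\{1\}$.

*Surjectivity.* Let $t\in C(A)$, and make $A$ a $\mathcal B$-algebra through $\kappa$. By (7) and Lemma 5(a), there is $x\in\check N(K)$ with $(gx)^{-1}(gx)'=\Gamma_y$. Choose a point $u_0\in\mathbb C$ at which $gx$ is regular, and put $c=(gx)(u_0)^{-1}$. Since $\Gamma_y$ is $\check{\mathfrak b}_-$-valued, uniqueness of solutions gives $cgx\in\check B_-(K)$.

The element $q_-=cgx\tau^{-1}u^{-\rho}$ satisfies $q_-^{-1}\theta(q_-)=F-\rho-ua(u)$. Lemma 4 for $\check B_-$ gives $q_-=b_0u^{-\eta}h_-$, with $b_0\in\check B_-(A)$.

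On the other hand, $q_-=cqx_1$, with $q$ as in Lemma 5(b) and $x_1\in\check N(A((u^{-1})))$. By (K1) for $(A[[u^{-1}]],\theta)$, we have $x_1\in\check N(A[[u^{-1}]])$. Therefore
$$u^\eta b_0^{-1}c\,u^{-\eta}=h_-x_1^{-1}h^{-1}\in\check G(A[[u^{-1}]]).$$
By the description of a Borel subgroup through limits under a regular cocharacter, this means that $b_0^{-1}c\in\check B_\eta(A)$.

Hence $c=b_1c_1$, with $b_1\in\check B_-(A)$ and $c_1\in\check N_w(A)$. Then $c_1gx\in\check B_-(K)$, so $\Delta_i(c_1g)$ has logarithmic derivative $y_i'/y_i$. Both polynomials are monic, so $\Delta_i(c_1g)=y_i$. This proves surjectivity.

These bijections show that $\widetilde X\to U$ factors through $C$. The resulting morphism is bijective on closed points and induces isomorphisms of completed local rings, so it is an isomorphism. Now take quotients by $\Sigma$. ∎

## 6. Proofs of the theorems

### Proof of Theorem A

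**(1)** The first assertion is part of Proposition 3. Suppose two critical points, possibly for different $w$, have the same character $\sigma$. By (5), the two values of $\Omega$ lie in the same joint eigenspace of $\mathcal A_e$. Both have top component $v$, so they are equal by (3).

**(2)** This follows from Propositions 3 and 6.

**(3)** By (2), $\widehat{\mathcal O}_{C,p}\cong\mathcal B_\sigma[[x_1,\dots,x_{\ell(w)}]]$ as a $\mathcal B_\nu$-algebra. Modulo the maximal ideal of $\mathcal B_\sigma$, the equations of $L$ form a system of coordinates, by transversality. The formal inverse function theorem gives $A_p\cong\mathcal B_\sigma$.

The idempotent of $\mathcal B_\sigma$ maps to $1\in A_p$, so the image of $\Omega_\nu$ lies in $M_\sigma\otimes A_p$. By (K4), the map
$$\iota_p:M_\sigma\to A_p,\qquad m\mapsto\mathsf S(m,\Omega_\nu),$$
is $\mathcal B_\sigma$-linear. Its image contains a unit because $\Omega_\nu(p)\ne0$. Thus it is surjective, and it is bijective by (K3).

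**(4)** For $w=1$, the algebra $A_p$ is the Milnor algebra by definition. Let $w=w_0$, so that $\check N_w=\check N$. Define regular vector fields on $U$ by
$$\xi_i=\sum_{i(j)=i}\psi_j(t_j)\frac{\partial}{\partial t_j}.$$
For every $t\in U$, the rational function $\phi_i$ has degree $\langle w_0\cdot\nu,\alpha_i^\vee\rangle\le-2$. Its poles are the roots of $y_i$, and its residues sum to zero. By (10), $\xi_i\log\Phi=0$ identically on $U$. The same holds for all iterated brackets of the $\xi_i$.

Near $p$, Proposition 6 identifies $C_{\rm red}$ analytically with an open subset of $\check N$. Consider the flow $c\mapsto\exp(\varepsilon E_i)c$. In the notation of that proof,
$$\Delta_k(\exp(\varepsilon E_i)cg)=y_k\big(1+\delta_{ik}\,\varepsilon\,\epsilon_i(x_-)\big).$$
So only the roots of colour $i$ move, and their velocities satisfy
$$-\sum_{i(j)=i}\frac{\dot t_j}{u-t_j}=\epsilon_i(x_-).$$
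Differentiating in $u$ gives $\dot t_j=\psi_j(t_j)$. Thus $\xi_i$ is tangent to $C_{\rm red}$ and generates this flow.

The $E_i$ generate $\operatorname{Lie}\check N$. We can therefore choose $\ell(w_0)$ iterated brackets of the $\xi_i$ that form a basis of $T_pC_{\rm red}$. Together with the constant vector fields along $L$, they form a frame near $p$. Since the brackets annihilate $\log\Phi$, the ideal of $C$ near $p$ is generated by the derivatives of $\log\Phi$ along $L$. Restricting to $L$ shows that $A_p$ is the Milnor algebra of $\log\Phi|_L$.

In both cases the residue form is nondegenerate, and
$$\mathsf S(m,\alpha_p(\varphi))=(\varphi,\iota_p(m))_p.$$
So $\alpha_p$ is the adjoint of the module isomorphism $\iota_p$ with respect to invariant nondegenerate forms. It is therefore a module isomorphism. ∎

### Proof of Theorem B

Let $w=w_0$. We first show that $X^\circ$ meets $\{\sigma\}\times\check N$ for every character $\sigma$. This is the genericity of nondegenerate Miura structures noted in [Fr2]; we include a proof valid for all $z$.

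Specialize $g$ at $\sigma$, and consider the schemes
$$Z_i=\{(c,u)\in\check G\times\mathbb A^1:\ \Delta_i(cg(u))=0\}.$$
The automorphism $(c,u)\mapsto(cg(u),u)$ identifies $Z_i$ with $\{\Delta_i=0\}\times\mathbb A^1$. So $Z_i$ is reduced of dimension $\dim\check G$, and its general fibre over $\check G$ is finite and reduced. For $i\ne k$, the intersection $Z_i\cap Z_k$ has smaller dimension, so its general fibre is empty.

Thus, for general $c\in\check G$, the polynomials $\Delta_i(cg)$ have simple roots and are pairwise coprime. For general $c$ they are also nonzero at every $z_s$. A general $c$ lies in $\check B_-\check N$, and left multiplication by $\check B_-$ only rescales these polynomials. Hence we may take $c\in\check N$. By Proposition 6, the roots form a point $p\in C$ with character $\sigma$, whose coordinates are distinct from each other and from the $z_s$.

Since $\check N$ is irreducible, the connected components of $C/\Sigma$ now correspond bijectively to the characters of $\mathcal B_\nu$. Summing Theorem A(3) and A(4) over all characters proves **(2)**.

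A Milnor algebra has one-dimensional socle. Hence each $M_\sigma$ contains exactly one eigenline, and that line is spanned by $\Omega_\nu(p)$. This proves **(1)**.

Finally, Theorem A(3), applied to all characters, shows that both $\kappa$ and $m\mapsto\mathsf S(m,\Omega_\nu)$ are injective. By Proposition 3, the image of the second map lies in $\kappa(\mathcal B_\nu)$. The dimensions agree by (K3), which proves **(3)**. ∎
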